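\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\Nb}{\mathrm{Nb}}
\newcommand{\eps}{\varepsilon}

\title{Linear Multi-Pass Streaming Lower Bounds\\ for Vertex Cover and All Covering CSPs}
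\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fei, Minzer and Wang proved a polynomial space lower bound for multi-pass streaming algorithms that beat the trivial approximation for Max-Cut, and asked for a linear one. Their hard problem is to distinguish bipartite graphs from graphs that are far from bipartite in edge deletions. For that problem, $O(\log n)$ passes are now known to bring the space down to $\widetilde O(\sqrt n)$.

We show that with vertex deletions no such saving is possible. For every $\eps>0$, a $p$-pass algorithm needs $\Omega_\eps(n/p)$ space to distinguish bounded-degree graphs that become bipartite after deleting $\eps n$ vertices from those with no independent set of size $\eps n$. In particular, beating the factor $2$ for Vertex Cover takes $\Omega(n/p)$ space. It also takes $\Omega(n)$ queries and $\Omega(n)$ degree in the sum-of-squares hierarchy, where linear bounds were known for the factor $7/6$.

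More generally, we prove a dichotomy for all covering CSPs of bounded degree, a class that includes the vertex-deletion version of every CSP. The guarantee of the basic linear program is attainable with $O(1)$ passes and $O(\log n)$ space, and any improvement takes $\Omega(n/p)$ space. The proof is a reduction of linear size built on high-dimensional expanders. Its soundness rests on a concentration lemma, which we prove using heat flow and $t$-intersecting families.
\end{abstract}

\tableofcontents

\section{Introduction}
For many optimization problems, a simple linear program gives the best approximation that we know how to compute. In the streaming model one can hope to prove unconditionally that nothing does better. Here the constraints of an instance on $n$ variables arrive in an adversarial order. A randomized algorithm reads them $p$ times, keeps $S$ bits of memory between items, and must answer correctly with probability $2/3$. Its running time is unrestricted.

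An instance of bounded degree fits in $O(n\log n)$ bits. The natural goal is therefore a bound $pS=\Omega(n)$ that takes effect exactly where the linear program stops. We prove such a bound for Vertex Cover and for a large class of problems containing it.

\subsection{Linear Space Against Many Passes}
For Max-Cut the threshold is the ratio $1/2$. Beating it in one pass takes $\Omega(\sqrt n)$ space~\cite{KKS15}, and in fact $\Omega(n)$ space~\cite{KK19}. Fei, Minzer and Wang~\cite{FMW25} proved the multi-pass bound $\Omega(n^{1/3}/p)$ and posed linear space as a challenge. They later showed that the basic linear program gives the threshold for every Max-CSP~\cite{FMW26a}, and improved the bound to $\max\{\Omega(\sqrt n/p),\,n2^{-O(p)}\}$~\cite{FMW26b}.

These theorems cannot be strengthened to $\Omega(n/p)$. Building on~\cite{GR99}, Fei and Rubinfeld~\cite{FR26} solve the gap problem of~\cite{FMW25} with $O(\log n)$ passes and $O(\sqrt n\log n)$ space. In the closely related bounded-degree query model, Yoshida~\cite{Yos26} gives sublinear satisfiability testers for all CSPs of bounded width.

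Bounds of $\Omega(n/p)$ are known for predicates that support pairwise independence, and for some small gap in every CSP of unbounded width~\cite{FMW26b}. They are streaming versions of query lower bounds of Bogdanov, Obata and Trevisan~\cite{BOT02} and of Fei~\cite{Fei25}. Both of those papers ask for the optimal gaps at which linear bounds hold.

Vertex Cover shows how much has been missing. In bounded-degree graphs, $O(1)$ queries estimate the minimum cover within a factor $2$ and an additive $\eps n$~\cite{PR07}. Beating the factor $2$ takes $\Omega(\sqrt n)$ queries, by an argument of Trevisan presented in~\cite{PR07}. The linear bound of~\cite{BOT02} applies only to factors below $7/6$.

\subsection{Main Results}
The \emph{degree} of an instance is the largest number of constraints containing one variable. A \emph{query} names a variable and returns the constraints containing it.

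\begin{theorem}\label{thm:vc}
For every $\eps\in(0,1/10)$ there is $d$ such that the following holds. Consider the problem of distinguishing between two kinds of simple $n$-vertex graphs of degree at most $d$:
\begin{enumerate}
\item graphs that become bipartite after deleting at most $\eps n$ vertices;
\item graphs with no independent set of size $\eps n$.
\end{enumerate}
Every $p$-pass streaming algorithm for this problem uses $\Omega_\eps(n/p)$ space, and every query algorithm makes $\Omega_\eps(n)$ queries.
\end{theorem}

The minimum vertex cover is at most $(1/2+\eps)n$ in the first case and at least $(1-\eps)n$ in the second. So the bounds apply to every approximation factor below $2$. The deleted vertices in the first case are necessary, by~\cite{GR99,FR26}. Our results do not determine the corresponding threshold for Max-Cut itself.

\paragraph{Covering CSPs:} Theorem~\ref{thm:vc} is one case of a general dichotomy.

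\begin{definition}\label{def:cover}
A \emph{covering template} consists of a finite set $D$, a rational cost function $c\colon D\to[0,1]$, a finite set of nonempty relations on $D$, and a \emph{safe value} $\top\in D$. We require that replacing any entry of a tuple in a relation by $\top$ gives a tuple in the same relation.

An instance $\cI$ is a list of constraints, possibly with repetitions. Each constraint applies a relation to a tuple of distinct variables. We write $\opt(\cI)$ for the minimum of $\E_u c(f(u))$ over assignments $f$ that satisfy \emph{all} constraints, where $u$ is a uniform variable.

The basic linear program chooses a distribution $\mu_u$ on $D$ for each variable, and for each constraint a distribution on its satisfying tuples with marginals $\mu_u$. We write $\lp(\cI)$ for the minimum of $\E_u\E_{a\sim\mu_u}c(a)$.
\end{definition}

Examples include hypergraph vertex cover and the other strict monotone CSPs of~\cite{KMTV11}. The problem of deleting the fewest variables to make an instance of a fixed CSP satisfiable is also an example, with $\top$ meaning ``deleted''. For $\alpha\ge\min c$, define the integrality gap curve
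\[
g(\alpha)=\sup\{\opt(\cJ):\lp(\cJ)\le\alpha\}.
\]

\begin{theorem}\label{thm:dich}
Fix a covering template and $\min c<\alpha<\beta$. Consider distinguishing $\opt(\cI)\le\alpha$ from $\opt(\cI)\ge\beta$ on instances with $n$ variables and degree at most $d$.
\begin{enumerate}
\item If $\beta>g(\alpha)$, then for every fixed $d$ this can be done with $O(1)$ queries, and with $O(1)$ passes and $O(\log n)$ space.
\item If $\beta<g(\alpha)$, then for some fixed $d$ this takes $\Omega(n)$ queries, and $\Omega(n/p)$ space with $p$ passes.
\end{enumerate}
\end{theorem}

The first item follows from~\cite{Yos11}, and our contribution is the second. For example, complete $r$-uniform hypergraphs show that every factor below $r$ for $r$-uniform vertex cover takes $\Omega(n/p)$ space.

\paragraph{Sum-of-squares:} the same graphs fool semidefinite hierarchies. A \emph{degree-$t$ pseudo-cover} of a graph is a linear functional $\widetilde{\mathbf E}$ on polynomials of degree at most $t$ in variables $x_v$, taken modulo $x_v^2=x_v$. It must satisfy $\widetilde{\mathbf E}[1]=1$, $\widetilde{\mathbf E}[f^2]\ge0$, and $\widetilde{\mathbf E}[(1-x_u)(1-x_v)f]=0$ for each edge $uv$, whenever the degrees allow.

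\begin{theorem}\label{thm:sos}
For every $\eps>0$ there are $d$ and $\delta>0$ such that, for infinitely many $n$, some $n$-vertex graph of degree at most $d$ has minimum vertex cover at least $(1-\eps)n$ and a degree-$\delta n$ pseudo-cover with $\widetilde{\mathbf E}[\sum_v x_v]\le(1/2+\eps)n$.
\end{theorem}

Schoenebeck~\cite{Sch08} proved a gap of $7/6-\eps$ at linear degree, and Tulsiani~\cite{Tul09} a gap of $1.36$ at degree $n^\delta$. The gap $2-\eps$ was known for $\Omega(n)$ rounds of the Lov\'asz--Schrijver linear hierarchy~\cite{STT07} and for $n^\delta$ rounds of Sherali--Adams~\cite{CMM09}.

\paragraph{Proof technique:} the thresholds above agree with those obtained from Unique Games~\cite{KR08,BK09,KMTV11}, whose NP-hardness is proved in the recent preprint~\cite{Ope26}. That route does not give linear bounds, because Unique Games is solved in subexponential time and at sublinear sum-of-squares degree~\cite{ABS15,BRS11}. We instead give a direct reduction of linear size.

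Several ingredients have earlier sources. The multi-party discrepancy framework follows~\cite{FMW25}. Turning an LP solution into a test follows~\cite{KMTV11}. Intersecting families entered the hardness of covering problems in~\cite{DS05,DGKR05}. High-dimensional expanders were used to shorten PCPs in~\cite{BMVY25}, and we treat them as approximate product spaces as in~\cite{GLL22}. We also have a recollection, which we could not verify, that a direct NP-hardness proof for Vertex Cover in the same collection as~\cite{Ope26} adds up many random tables and measures distance by a maximum over locally valid labelings. We claim no priority for that idea. The main new step is to make such a test sound on a complex of bounded degree.

\subsection{The Underlying Communication Problem}
Let $V_1,\dots,V_k$ be disjoint finite sets, and give $X\subseteq V_1\times\dots\times V_k$ the uniform measure. For $\sigma\in X$ and $\emptyset\ne I\subsetneq[k]$ we call $\sigma_I=(\sigma_i)_{i\in I}$ a \emph{face} of type $I$. Let $d(\tau)$ be the number of $\sigma\in X$ that extend the face $\tau$. For $I\subseteq[k]$, let $E_I$ be conditional expectation given $\sigma_I$, and write $\bar I=[k]\setminus I$.

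\begin{definition}
$X$ is a \emph{$(k,\xi,\Delta)$-complex} if $d(\tau)\le\Delta$ for all faces, and $\|E_IE_J-E_{I\cap J}\|\le\xi$ on $L^2(X)$ for all $I,J\subseteq[k]$.
\end{definition}

\begin{lemma}\label{lem:hdx}
For every $k\ge3$ and $\xi>0$ there are $\Delta$ and a sequence of $(k,\xi,\Delta)$-complexes whose sizes tend to infinity, with bounded ratios between consecutive sizes.
\end{lemma}
\begin{proof}
Deferred to Section~\ref{sec:hdx}, where it is deduced from~\cite{KO18}.
\end{proof}

Fix such a complex, a number of players $K$, and a prime $q\ge K\Delta$. An \emph{assignment} $y$ gives each face $\tau$ a pair $y_\tau$ of univariate polynomials over $\F_q$ of degree less than $d(\tau)$.

Let $\c{E}$ be the set of triples $e=(\sigma,\{I,\bar I\},h)$ with $\sigma\in X$, $\emptyset\neq I\subsetneq[k]$ and $h\in[K]$. We call $e$ an \emph{equation of player $h$ at $\sigma$}, with \emph{endpoints} $\sigma_I$ and $\sigma_{\bar I}$. Each face $\tau$ is an endpoint of exactly $d(\tau)$ equations of each player. Give the $Kd(\tau)$ equations with endpoint $\tau$ distinct public points $t_{\tau,e}\in\F_q$. For $e$ with endpoints $\tau,\tau'$, put
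\[
z_e(y)=y_\tau(t_{\tau,e})+y_{\tau'}(t_{\tau',e})\in\F_q^2 .
\]

\begin{definition}[Hidden Polynomials Problem]
For each of their equations $e$, a player privately receives $(a_e,b_e)\in\F_q^2$. An assignment $y$ \emph{satisfies} $e$ if $z_e(y)_2=a_e\,z_e(y)_1+b_e$. The players communicate on a shared blackboard and try to distinguish two distributions.
\begin{enumerate}
\item {\bf The no distribution $\Dno$:} all pairs $(a_e,b_e)$ are independent and uniform.
\item {\bf The yes distribution $\Dyes$:} an assignment $y$ and the $a_e$ are independent and uniform, and the $b_e$ are set so that $y$ satisfies every equation.
\end{enumerate}
An input is \emph{sound} if no assignment satisfies more than a $5/K$ fraction of $\cE$.
\end{definition}

\begin{theorem}\label{thm:comm}
For all $k,K\ge3$ and $\Delta$, and all large enough primes $q$, the following hold on every $(k,\xi,\Delta)$-complex with $\xi\le1/(4K)$.
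\begin{enumerate}
\item An input from $\Dno$ is sound with probability at least $1-2^{-|\cE|}$.
\item The acceptance probabilities of an $s$-bit protocol under $\Dyes$ and $\Dno$ differ by at most $2^{s-|\cE|}$.
\end{enumerate}
\end{theorem}

\subsection{Proof Overview}
\subsubsection{Two Ways to Move a Point}
A point of our construction is a tuple $\sigma\in X$ together with $k$ tables, one for each $\sigma_i$. An assignment $y$ selects one entry from each table. The \emph{score} of the point is $k^{-1/2}$ times the sum of the selected entries.

Two kinds of moves change the score by only $O(\eta)$. A \emph{public move} replaces $\eta\sqrt k$ of the $\sigma_i$ and their tables. A \emph{private move} of player $h$ keeps $\sigma$ and perturbs the tables in a way that is small for every $y$ satisfying that player's equations at $\sigma$.

In the yes case the score is roughly Gaussian, so these moves rarely change its sign. We show that in the no case they make a large set of points almost fill the space of tables over the tuples where it is present. This contrast turns any LP gap into a hard instance.

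\subsubsection{Soundness in Bounded Degree}
Once a single $\sigma_i$ is known, only a constant-size piece of $X$ remains, and the equations on that piece can be satisfied. So we cannot decode a solution after fixing part of $\sigma$. A decoder can only be refuted using two \emph{disjoint} faces.

We smooth the given set along public moves to get a function $F$. For each $I\subseteq[k]$ we extract a short list of table entries from the gradient of $E_IF$. On a sound input, a locally valid $y$ almost never meets the lists of two disjoint sets $I$ and $J$. Each block has little effect on $F$, so the sets $I$ on which $y$ carries much gradient form a $t$-intersecting family with $t=\Omega(k^{1/4})$. Such a family has negligible measure. The gradient is therefore a cheap direction for private moves, which gives the concentration.

\section{Transforming Hidden Polynomials into Covering CSPs}
This section proves the following reduction, assuming a concentration lemma that is proved in Section~\ref{sec:conc}. Theorems~\ref{thm:vc}, \ref{thm:dich} and~\ref{thm:sos} are deduced from it in the appendices.

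\begin{theorem}\label{thm:red}
Fix a covering template, an instance $\cJ$ and $\eps\in(0,1)$. There are $k,K\ge3$ and $0<\xi\le1/(4K)$ such that for every $\Delta$ and prime $q\ge K\Delta$ there are constants $C,d$ with the following property. On every $(k,\xi,\Delta)$-complex $X$, each input of the Hidden Polynomials Problem determines an instance $\cI$ on $C|X|$ variables such that:
\begin{enumerate}
\item {\bf Locality:} $\cI$ is the concatenation of $K$ lists. The $h$-th list depends only on the input of player $h$, and is a subset of a public list of degree at most $d$.
\item {\bf Completeness:} if some $y$ satisfies all equations, then $\opt(\cI)\le\lp(\cJ)+\eps$.
\item {\bf Soundness:} if the input is sound, then $\opt(\cI)\ge\opt(\cJ)-\eps$.
\end{enumerate}
\end{theorem}

\subsection{Points, Scores and Moves}
Fix an integer $N\ge2$ and $\eta\in(0,1)$. For a vertex $v\in V_i$, let $\lab_v(y)$ encode the tuple $(y_\tau)_{\tau\ni v}$ as an element of a set $\Sigma$. The size of $\Sigma$ depends only on $k,\Delta,q$. Let
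\[
\Theta=(\R/2\pi\mathbb Z)^{[k]\times\Sigma\times[N]},\qquad \Omega=X\times\Theta,
\]
with uniform measures. A \emph{point} $x=(\sigma,\theta)\in\Omega$ has $k$ \emph{blocks} $x_i=(\sigma_i,\theta_i)$. We write $\mathrm{ham}(x,x')$ for the number of blocks in which two points differ. For $A\subseteq\Omega$, let $\mu_\sigma(A)$ be the measure of $\{\theta:(\sigma,\theta)\in A\}$.

Divide the circle into equal half-open arcs of length at most $\eta/\sqrt k$. A \emph{cell} is a set $\{\sigma\}\times(\text{a product of such arcs})$.

The \emph{score} $s_y(x)\in\R^N$ is defined by
\[
s_y(x)_\nu=\frac1{\sqrt k}\sum_{i=1}^k\cos\theta_{i,\lab_{\sigma_i}(y),\nu}.
\]
Each of its coordinates varies by at most $\eta$ within a cell. A permutation $\pi$ of $[N]$ acts on points by moving layer $\nu$ of $\theta$ to layer $\pi(\nu)$. This action preserves $\sigma$ and the measure, and $s_y(\pi x)_{\pi(\nu)}=s_y(x)_\nu$.

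Call $y$ \emph{$(\sigma,h)$-valid} if it satisfies all equations of player $h$ at $\sigma$. For $w\in\R^{[k]\times\Sigma\times[N]}$, write $w_{i,\ell}\in\R^N$ for its pieces, and define the seminorms
\[
|w|_{\sigma,y}=\frac1{\sqrt k}\sum_{i=1}^k\|w_{i,\lab_{\sigma_i}(y)}\|_2,
\qquad
\|w\|_{\sigma,h}=\max_{y\ (\sigma,h)\text{-valid}}|w|_{\sigma,y}.
\]
An empty maximum is $0$. By Cauchy--Schwarz, both seminorms are at most $\|w\|_2$.

\begin{definition}
A point $x$ is \emph{$h$-close to} $x'=(\sigma,\theta)$ if there is $w$ with $\|w\|_{\sigma,h}\le\eta$ and $\mathrm{ham}(x,(\sigma,\theta+w))\le\eta\sqrt k$. For $A\subseteq\Omega$, let $\Nb_h(A)$ be the set of $x'$ such that some $x\in A$ is $h$-close to $x'$.
\end{definition}

If $x$ is $h$-close to $x'=(\sigma,\theta)$ and $y$ is $(\sigma,h)$-valid, then
\begin{equation}\label{eq:close}
\|s_y(x)-s_y(x')\|_\infty\le3\eta.
\end{equation}
Indeed, adding $w$ changes each score by at most $\eta$, and each replaced block changes it by at most $2/\sqrt k$.

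\begin{lemma}[Concentration lemma]\label{lem:conc}
For all $\eta,\gamma\in(0,1)$ and all large enough $k$, there are $K\ge3$ and $0<\xi\le1/(4K)$ such that the following holds for all $\Delta,q,N$. On every $(k,\xi,\Delta)$-complex, for every sound input and every union of cells $A$,
\[
\E_{\sigma\in X,\ h\in[K]}\Big[\mu_\sigma(A)\,\big(1-\mu_\sigma(\Nb_h(A))\big)\Big]\le\gamma.
\]
\end{lemma}
\begin{proof}
Deferred to Section~\ref{sec:conc}.
\end{proof}

\subsection{The Construction}\label{sec:construction}
Let $U$ be the variable set of $\cJ$, and let $r$ be the maximum arity of the template. Take an optimal rational solution of the linear program of $\cJ$, with common denominator $N\ge2$. For each $u\in U$, choose $f_u\colon[N]\to D$ that maps the uniform distribution to $\mu_u$.

Consider a constraint of $\cJ$ with relation $R$ and variables $u_1,\dots,u_{r'}$. Its local distribution is uniform on a list of $N$ tuples of $R$. Since the marginals agree, there are permutations $\pi_1,\dots,\pi_{r'}$ of $[N]$ with
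\begin{equation}\label{eq:perm}
\big(f_{u_1}(\pi_1(\nu)),\dots,f_{u_{r'}}(\pi_{r'}(\nu))\big)\in R\qquad\text{for all }\nu\in[N].
\end{equation}

The variables of $\cI$ are the pairs $(u,Q)$, where $u\in U$ and $Q$ is a cell. For each constraint of $\cJ$ as above, player $h$ places the relation $R$ on $(u_1,Q_1),\dots,(u_{r'},Q_{r'})$ whenever there is a point $x'$ such that each $Q_j$ contains a point $h$-close to $\pi_jx'$.

We take $\eta$ to be a small constant multiple of $\eps/N^2$. We set $\beta_0=\eps/(2|D|)$ and $\gamma=\eps\beta_0/(2r|U||D|)$. Finally we take $k\ge\eta^{-2}$ large, and $K,\xi$ as in Lemma~\ref{lem:conc}.

\subsection{Analyzing the Construction}
\begin{proof}[Proof of Theorem~\ref{thm:red}]
\emph{Locality.} Close points share a vertex of $X$, because $\eta\sqrt k<k$. So the cells in any constraint lie over tuples that all meet one tuple $\sigma$. Each vertex lies in at most $\Delta$ tuples, and each tuple carries a constant number of cells. The list of all constraints of this form therefore has bounded degree.

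\medskip\noindent
\emph{Completeness.} For an arbitrary assignment $y$, say that a cell is \emph{won by $\nu$} if, at all of its points, coordinate $\nu$ of $s_y$ exceeds every other coordinate by more than $6\eta$. Define
\[
f^y(u,Q)=\begin{cases}f_u(\nu)&\text{if $Q$ is won by $\nu$,}\\ \top&\text{if $Q$ has no winner.}\end{cases}
\]
We prove two facts.
\begin{enumerate}
\item[(a)] For every $y$ and $\sigma$, the average cost of $f^y$ on the variables over $\sigma$ is at most $\lp(\cJ)+\eps$.
\item[(b)] If player $h$ creates a constraint using a point $x'$ over $\sigma$, and $y$ is $(\sigma,h)$-valid, then $f^y$ satisfies that constraint.
\end{enumerate}
For (a), note that at every point of a cell with no winner, two coordinates of $s_y$ are within $8\eta$ of each other. For uniform $\theta$, the difference of two coordinates is a normalized sum of $k$ independent bounded variables with mean $0$ and variance $1$. By the Berry--Esseen theorem, the fraction of cells with no winner is $O(N^2(\eta+k^{-1/2}))\le\eps$. By symmetry each $\nu$ wins at most a $1/N$ fraction of the cells, and (a) follows.

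For (b), let $\nu$ be a largest coordinate of $s_y(x')$. If $Q_j$ is won by $\nu_j$, then by~\eqref{eq:close} $\nu_j$ is the unique largest coordinate of $s_y(\pi_jx')$. Hence $\nu_j=\pi_j(\nu)$. The tuple assigned by $f^y$ is thus the tuple in~\eqref{eq:perm} with some entries replaced by $\top$, so it lies in $R$.

Applying (a) and (b) to an assignment that satisfies all equations proves completeness.

\medskip\noindent
\emph{Soundness.} Let $f$ satisfy all constraints of $\cI$. Let $A_{u,a}$ be the union of the cells $Q$ with $f(u,Q)=a$. Call $a$ \emph{popular} for $u$ at $\sigma$ if $\mu_\sigma(A_{u,a})\ge\beta_0$. Every $u$ has a popular value at every $\sigma$.

Call $(\sigma,h)$ \emph{good} if $\mu_\sigma(\Nb_h(A_{u,a}))>1-1/r$ for all $u$ and all $a$ popular for $u$ at $\sigma$. By Lemma~\ref{lem:conc} and Markov's inequality, at most a fraction $|U||D|r\gamma/\beta_0=\eps/2$ of the pairs are not good.

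Fix a good pair, and let $a_u$ be a cheapest popular value for $u$ at $\sigma$. Consider a constraint of $\cJ$, with relation $R$ and permutations $\pi_j$. By a union bound, some point $x'$ over $\sigma$ has $\pi_jx'\in\Nb_h(A_{u_j,a_{u_j}})$ for all $j$. So player $h$ placed $R$ on variables to which $f$ gives the values $a_{u_1},\dots,a_{u_{r'}}$, and this tuple lies in $R$.

It follows that $(a_u)_{u\in U}$ is a solution of $\cJ$. For each $u$, unpopular values occupy at most $|D|\beta_0=\eps/2$ of the cells over $\sigma$. The average cost of $f$ over $\sigma$ is therefore at least $\opt(\cJ)-\eps/2$. Averaging over $(\sigma,h)$ finishes the proof.
\end{proof}

\section{Proving the Concentration Lemma}\label{sec:conc}
In this section $E_I$ denotes conditional expectation on $\Omega$ given the blocks $(x_i)_{i\in I}$. It is the tensor product of the earlier operator with a conditional expectation on the product space $\Theta$. So we still have $\|E_IE_J-E_{I\cap J}\|\le\xi$. We write $E_{-j}=E_{[k]\setminus\{j\}}$. The notation $I\sim\rho$ means that $I$ contains each element of $[k]$ independently with probability $\rho$.

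\subsection{Preparatory Statements}
The first lemma reconstructs a function of small total influence from its conditional expectations on sparse random sets of blocks.

\begin{lemma}\label{lem:extrap}
For every $\kappa>0$ there is an integer $M$, depending only on $\kappa$, such that the following holds. For $F\colon\Omega\to[0,1]$, the function
\[
G=\sum_{m=1}^M(-1)^{m+1}\binom Mm\E_{I\sim4^{-m}}\big[E_IF\big]
\]
satisfies $\|F-G\|_2^2\le\kappa\sum_{j}\|F-E_{-j}F\|_2^2+O_{k,\kappa}(\xi)$.
\end{lemma}
\begin{proof}
Choose $M$ so that $(1-4^{-s})^{2M}\le\kappa s$ for all integers $s\ge0$. This is possible because the inequality is automatic for $s=0$ and for $s\ge1/\kappa$.

Consider the real algebra with basis $(e_I)_{I\subseteq[k]}$ and product $e_Ie_J=e_{I\cap J}$. Sending $e_I$ to the function $S\mapsto\mathbf 1[S\subseteq I]$ identifies it with the algebra of all real functions of $S\subseteq[k]$. Let $\phi$ be the combination of the $e_I$ that appears in the definition of $G$. Then $1-\phi$ is the function $(1-4^{-|S|})^M$, and $\sum_j(1-e_{[k]\setminus\{j\}})$ is the function $|S|$. Hence there is an element $\psi$, depending only on $k$ and $\kappa$, with
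\[
\kappa\sum_j\big(1-e_{[k]\setminus\{j\}}\big)=(1-\phi)^2+\psi^2 .
\]
Let $\Phi$ be the linear map $e_I\mapsto E_I$. Its values are self-adjoint, and $\|\Phi(a^2)-\Phi(a)^2\|\le\xi\|a\|_1^2$, where $\|a\|_1$ is the sum of the absolute values of the coefficients of $a$. Apply $\Phi$ to the identity above and evaluate the quadratic forms at $F$. The lemma follows since $\|\Phi(\psi)F\|_2^2\ge0$.
\end{proof}

The second lemma is dimension-free. This matters because $|\Sigma|$ is fixed after the other parameters. Let $P_tG(\sigma,\theta)=\E_\zeta G(\sigma,\theta+\sqrt{2t}\,\zeta)$ be the heat semigroup on $\Theta$, where $\zeta$ is a standard Gaussian vector. Gradients are taken in $\theta$. For $t_0>0$, put
\[
\mathcal WG=\int_0^{t_0}\nabla P_tG\,dt,\qquad B=\sqrt{2t_0}.
\]

\begin{lemma}\label{lem:heat}
Let $G\colon\Omega\to\R$ be bounded and measurable.
\begin{enumerate}
\item $\|\mathcal WG(x)\|_2\le B\|G\|_\infty$ for every $x$, and $\E_x\|\mathcal WG(x)\|_2^2\le B^2\|G\|_2^2$.
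\item If $H$ is Lipschitz in $\theta$, then $\langle H,G-P_{t_0}G\rangle=\E_x\langle\nabla H(x),\mathcal WG(x)\rangle$.
\item $\|P_{t_0}G-\overline G\|_2\le e^{-t_0}\|G\|_2$, where $\overline G(\sigma)=\E_\theta G(\sigma,\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\nabla P_tG(x)=(2t)^{-1/2}\E_\zeta[\zeta\,G(\sigma,\theta+\sqrt{2t}\,\zeta)]$. Taking the inner product with a unit vector and applying Cauchy--Schwarz gives
\[
\|\nabla P_tG(x)\|_2\le(2t)^{-1/2}\big(P_t(G^2)(x)\big)^{1/2}.
\]
Since $\int_0^{t_0}(2t)^{-1/2}dt=B$, the first item follows by the triangle inequality.

The operator $P_t$ multiplies the Fourier coefficient at an integer frequency $\omega$ by $e^{-t\|\omega\|_2^2}$. The other two items follow from Parseval's identity.
\end{proof}

Finally, we use Frankl's bound on intersecting families, in its form for biased measures.

\begin{lemma}[\cite{Fra87}]\label{lem:frankl}
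Let $\mathcal F$ be a family of subsets of $[k]$ with $|I\cap J|\ge t$ for all $I,J\in\mathcal F$, including $I=J$. Then $\Pr_{I\sim\rho}[I\in\mathcal F]\le3^{-t}$ for all $\rho\le1/4$.
\end{lemma}

To recall the reason, take $t$ to be an integer. Shifting preserves both the hypothesis and the measure. Every member $I$ of a shifted $t$-intersecting family has $|I\cap[t+2m]|\ge t+m$ for some $m$. This says that a walk that steps up with probability $\rho$ reaches height $t$, which has probability at most $(\rho/(1-\rho))^t$.

\subsection{Proof of Lemma~\ref{lem:conc}}
Put $L=1/\eta$. Fix $t_0$ with $e^{-t_0}\le\gamma/4$, and let $M$ be given by Lemma~\ref{lem:extrap} for $\kappa=(\gamma\eta/8)^2$. The constants $L,B,M$ depend only on $\eta$ and $\gamma$. We may assume that $A$ is nonempty.

\paragraph{Smoothing along the two kinds of moves:} define
\[
F(x)=\max\Big\{0,\ 1-\frac{\mathrm{ham}(x,A)}{\eta\sqrt k}\Big\}.
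\]
This function is constant on cells. Changing one block changes it by at most $L/\sqrt k$, so
\begin{equation}\label{eq:bdd}
\|F-E_{-j}F\|_\infty\le L/\sqrt k\qquad\text{for all }j.
\end{equation}
For each player $h$, define
\[
H_h(\sigma,\theta)=\max\Big\{0,\ 1-L\inf\big\{\|w\|_{\sigma,h}:F(\sigma,\theta+w)>0\big\}\Big\},
\]
where an empty infimum is $+\infty$. Then $H_h=1$ wherever $F>0$, and $H_h=0$ outside $\Nb_h(A)$. Also $\overline F(\sigma)\ge\mu_\sigma(A)$. Therefore
\begin{equation}\label{eq:target}
\E_\sigma\big[\mu_\sigma(A)(1-\mu_\sigma(\Nb_h(A)))\big]\le\E\big[\overline F\,(1-H_h)\big]=\langle H_h,F-\overline F\rangle .
\end{equation}
By the triangle inequality, $|H_h(\sigma,\theta+w)-H_h(\sigma,\theta)|\le L\|w\|_{\sigma,h}$. Hence $H_h$ is Lipschitz, and by Rademacher's theorem it is differentiable almost everywhere. At each point of differentiability, $|\langle\nabla H_h,w\rangle|\le L\|w\|_{\sigma,h}$ for all $w$.

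Let $G$ be the function from Lemma~\ref{lem:extrap}. By~\eqref{eq:bdd}, $\|F-G\|_2^2\le(\gamma/8)^2+O_{k,\kappa}(\xi)$. This is at most $(\gamma/4)^2$ once $\xi$ is small in terms of $k,\eta,\gamma$. Write
\[
F-\overline F=(1-P_{t_0})G+(1-P_{t_0})(F-G)+(P_{t_0}F-\overline F).
\]
The last two terms each have $L^2$ norm at most $\gamma/4$. By Lemma~\ref{lem:heat},
\begin{equation}\label{eq:ibp}
\langle H_h,F-\overline F\rangle\le\frac\gamma2+L\E_{x=(\sigma,\theta)}\|\mathcal WG(x)\|_{\sigma,h}.
\end{equation}

\paragraph{Extracting lists:} for $I\subseteq[k]$, let $w^I=\mathcal WE_IF$. This vector depends only on the blocks in $I$. It vanishes on the coordinates outside those blocks, and $\|w^I(x)\|_2\le B$. Define
\[
\Lambda_I(x)=\big\{(i,\ell)\in I\times\Sigma:\|w^I(x)_{i,\ell}\|_2\ge1/k\big\},\qquad\text{so that }|\Lambda_I(x)|\le B^2k^2 .
\]
Say that $y$ \emph{hits} $I$ at $x$ if $(i,\lab_{\sigma_i}(y))\in\Lambda_I(x)$ for some $i$. If it does not, then
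\begin{equation}\label{eq:nohit}
|w^I(x)|_{\sigma,y}\le k^{-1/2}.
\end{equation}
Call a pair $(x,h)$, with $x=(\sigma,\theta)$, \emph{regular} if both of the following hold.
\begin{enumerate}
\item[(R1)] $\|w^{I\cup\{j\}}(x)-w^I(x)\|_2\le2BL/\sqrt k$ for all $I$ and all $j\notin I$.
\item[(R2)] No $(\sigma,h)$-valid assignment hits two disjoint sets at $x$.
\end{enumerate}

\begin{claim}\label{cl:regular}
A random pair $(x,h)$ is irregular with probability at most $k^22^k\xi^2+5\cdot6^kB^4k^4/K$.
\end{claim}
\begin{proof}
For $j\notin I$ we have
\[
E_{I\cup\{j\}}F-E_IF=E_{I\cup\{j\}}(F-E_{-j}F)+(E_{I\cup\{j\}}E_{-j}-E_I)F.
\]
The first term is bounded by $L/\sqrt k$ everywhere, and the second has $L^2$ norm at most $\xi$. Apply $\mathcal W$ and the first item of Lemma~\ref{lem:heat}. By Markov's inequality, (R1) fails for this choice of $I$ and $j$ with probability at most $k\xi^2/L^2\le k\xi^2$. There are at most $k2^k$ choices.

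For (R2), the empty set is never hit, so fix disjoint nonempty sets $I,J$. Fix also $\theta$. The list $\Lambda_I$ is now a function of $\sigma_I$. Each of its elements $(i,\ell)$ has $i\in I$, so it specifies at most one candidate value for $y_{\sigma_I}$. Since $J\subseteq\bar I$, the list $\Lambda_J$ is a function of $\sigma_{\bar I}$, and each of its elements specifies at most one candidate for $y_{\sigma_{\bar I}}$. Thus every face of type $I$ or $\bar I$ has at most $B^2k^2$ candidates, and they depend on that face alone.

Let $p_0$ be the probability over $(\sigma,h)$ that some $(\sigma,h)$-valid assignment hits both $I$ and $J$. When this happens, some pair of candidates satisfies the equation $(\sigma,\{I,\bar I\},h)$. Choose a uniformly random candidate for each face that has one, and arbitrary values elsewhere. In expectation, the resulting assignment satisfies at least a $p_0/(B^4k^4)$ fraction of the equations of type $\{I,\bar I\}$. These form at least a $2^{-k}$ fraction of $\cE$. The input is sound, so $p_0\le5\cdot2^kB^4k^4/K$.

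Now average over $\theta$ and sum over the at most $3^k$ pairs $I,J$.
\end{proof}

\paragraph{Finding an intersecting family:} put $t=k^{1/4}/(2BL)$ and $\omega_k=2k^{-1/4}+B3^{-t}$.

\begin{claim}\label{cl:small}
If $(x,h)$ is regular, then $\|\mathcal WG(x)\|_{\sigma,h}\le2^M\omega_k$.
\end{claim}
\begin{proof}
Fix a $(\sigma,h)$-valid $y$ and write $Z(I)=|w^I(x)|_{\sigma,y}\in[0,B]$. By (R1), adding or removing one element of $I$ changes $Z(I)$ by at most $2BL/\sqrt k$. Let
\[
\mathcal F=\{I:Z(I)>k^{-1/4}+k^{-1/2}\}.
\]
Suppose that $I,J\in\mathcal F$ and $|I\cap J|\le t$. Then
\[
Z(J\setminus I)\ge Z(J)-t\cdot2BL/\sqrt k>k^{-1/2}.
\]
By~\eqref{eq:nohit}, $y$ hits the disjoint sets $I$ and $J\setminus I$. This contradicts (R2).

So Lemma~\ref{lem:frankl} applies to $\mathcal F$, and $\E_{I\sim\rho}Z(I)\le\omega_k$ for every $\rho\le1/4$. By linearity of $\mathcal W$ and the triangle inequality,
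\[
|\mathcal WG(x)|_{\sigma,y}\le\sum_{m=1}^M\binom Mm\E_{I\sim4^{-m}}Z(I)\le2^M\omega_k.
\]
This holds for every valid $y$, which proves the claim.
\end{proof}

\paragraph{Finishing the proof:} for every pair $(x,h)$ we have $\|\mathcal WG(x)\|_{\sigma,h}\le2^MB$. Combining~\eqref{eq:target}, \eqref{eq:ibp} and the two claims, the expectation in Lemma~\ref{lem:conc} is at most
\[
\frac\gamma2+L2^M\Big(\omega_k+Bk^22^k\xi^2+\frac{5\cdot6^kB^5k^4}{K}\Big).
\]
Since $\omega_k\to0$, we have $L2^M\omega_k\le\gamma/4$ for all large $k$. Given $k$, choose $K$ large and then $\xi\le1/(4K)$ small, so that the remaining terms contribute at most $\gamma/4$. None of these choices depends on $\Delta$, $q$ or $N$. \qed

\section{Bounding the Discrepancy of Hidden Polynomials}
We now prove Lemma~\ref{lem:hdx} and Theorem~\ref{thm:comm}.

\subsection{The Complexes}\label{sec:hdx}
We use the coset complexes of Kaufman and Oppenheim~\cite{KO18}. For every $k\ge3$ and $\lambda>0$, they give pure $k$-partite complexes of dimension $k-1$ and bounded degree that are one-sided $\lambda$-local spectral expanders. This means the following, with the uniform measure on top faces. In the link of every face of codimension at least two, including the empty face, the random walk on the weighted $1$-skeleton has second eigenvalue at most $\lambda$.

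The top faces of the $s$-th complex correspond to the elements of the group generated by elementary $k\times k$ matrices over $\F[T]/(T^s)$, for a fixed finite field $\F$. So consecutive sizes differ by a bounded factor.

\begin{proof}[Proof of Lemma~\ref{lem:hdx}]
The deduction is standard; compare~\cite{DD19,GLL22}. Take $\lambda=\xi/k^3$. For disjoint $S,I,J\subseteq[k]$, let
\[
\chi(I,J\mid S)=\|(E_{S\cup I}-E_S)(E_{S\cup J}-E_S)\|=\|E_{S\cup I}E_{S\cup J}-E_S\| .
\]
This is symmetric in $I$ and $J$.

Condition on $\sigma_S$. Take functions $f(\sigma_i)$ and $f'(\sigma_j)$ with mean $0$ and variance $1$, where $i\ne j$ lie outside $S$. Consider the function on the vertices of the link that equals $f$ on $V_i$, equals $f'$ on $V_j$, and vanishes elsewhere. It has mean $0$ and Rayleigh quotient $\E[ff']/(k-|S|-1)$. So $\E[ff']\le k\lambda$, and Cauchy--Schwarz over $\sigma_S$ gives $\chi(\{i\},\{j\}\mid S)\le k\lambda$.

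For $i\notin S\cup I\cup J$, put $S'=S\cup I$. Then
\[
(E_{S'\cup\{i\}}-E_{S'})(E_{S\cup J}-E_S)=(E_{S'\cup\{i\}}-E_{S'})(E_{S'\cup J}-E_{S'})(E_{S\cup J}-E_S).
\]
Hence $\chi(I\cup\{i\},J\mid S)\le\chi(I,J\mid S)+\chi(\{i\},J\mid S\cup I)$. Induction and symmetry give $\chi(I,J\mid S)\le|I||J|k\lambda\le\xi$.
\end{proof}

\subsection{Small Sets of Equations are Independent}
The next lemma is the usual argument for expander codes~\cite{SS96}. For $T\subseteq\cE$, call a face $\tau$ \emph{light} if it is an endpoint of at most $d(\tau)$ equations of $T$. Otherwise call it \emph{heavy}.

\begin{lemma}\label{lem:light}
Suppose that $\xi\le1/(4K)$ and $|T|\le|X|/(4K)$. Then at least half of the equations of $T$ have a light endpoint. Moreover, for uniform $y$, the vectors $(z_e(y))_{e\in T}$ are independent and uniform.
\end{lemma}
\begin{proof}
Fix a type $\{I,\bar I\}$. Let $T'$ be the set of equations in $T$ of this type, and put $\alpha=|T'|/|X|$. The sum of $d(\tau)$ over heavy faces of type $I$ is at most $|T'|$. So $\sigma_I$ is heavy with probability at most $\alpha$, and the same holds for $\sigma_{\bar I}$. Since $\|E_IE_{\bar I}-E_\emptyset\|\le\xi$, both are heavy with probability at most $\alpha^2+\xi\alpha$. The number of equations of this type with two heavy endpoints is therefore at most
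\[
K|X|(\alpha^2+\xi\alpha)\le|T'|/2.
\]
Summing over types proves the first statement.

For the second statement, use induction on $|T|$. Choose $e\in T$ with a light endpoint $\tau$. The values of $y_\tau$ at any $d(\tau)$ distinct points are independent and uniform. So $z_e(y)$ is uniform given all other $z_{e'}(y)$ with $e'\in T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comm}}
\paragraph{Soundness of $\Dno$:} we have $\sum_\tau Kd(\tau)=2|\cE|$, so there are $q^{4|\cE|/K}$ assignments. Under $\Dno$, a fixed assignment satisfies each equation independently with probability $1/q$. The input is therefore unsound with probability at most
\[
q^{4|\cE|/K}\cdot2^{|\cE|}\cdot q^{-5|\cE|/K}.
\]
This is at most $2^{-|\cE|}$ when $q\ge4^K$.

\paragraph{One equation:} as in the pattern matrix method~\cite{She11}, we combine bounded independence with a gadget that has small singular values. For $f\colon\F_q^2\to\mathbb C$, define
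\[
\mathcal Tf(z)=\E_{a\in\F_q}f(a,z_2-az_1),\qquad \mathcal T_0f=\mathcal Tf-\E f.
\]
Let $\mathbf e(s)=e^{2\pi is/q}$. The operator $\mathcal T$ sends the character $\mathbf e(\alpha a+\beta b)$ to $\mathbf e(\beta z_2)\mathbf 1[\alpha=\beta z_1]$. For $\beta\ne0$ these images are pairwise orthogonal, with mean $0$ and norm $q^{-1/2}$. For $\beta=0$ and $\alpha\ne0$ they vanish. Thus $\mathcal T_0$ always outputs a function of mean $0$. It has norm $q^{-1/2}$ on $L^2$ and norm at most $2$ on $L^\infty$.

\paragraph{Rectangles:} let $\mathcal R=A_1\times\dots\times A_K$ be a rectangle of inputs, and let $\cE_h$ be the set of equations of player $h$. Given $y$, the inputs under $\Dyes$ are independent. The input of player $h$ lies in $A_h$ with probability $\mathcal T^{\otimes\cE_h}\mathbf 1_{A_h}$, evaluated at $(z_e(y))_{e\in\cE_h}$. Expanding $\mathcal T=\E+\mathcal T_0$ in every coordinate gives
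\begin{equation}\label{eq:expand}
\Dyes(\mathcal R)=\sum_{T\subseteq\cE}\ \E_y\prod_{h=1}^KL_{h,T}(z(y)).
\end{equation}
Here $L_{h,T}$ is obtained from $\mathbf 1_{A_h}$ by applying $\mathcal T_0$ in the coordinates of $T\cap\cE_h$ and averaging over the others.

The term $T=\emptyset$ equals $\Dno(\mathcal R)$. If $0<|T|\le|X|/(4K)$, then the factors are independent by Lemma~\ref{lem:light}. One of them has mean $0$, so the term vanishes.

For larger $T$, note that each face is an endpoint of only $d(\tau)$ equations of one player. So $(z_e(y))_{e\in\cE_h}$ is uniformly distributed for each $h$. With $m=|T\cap\cE_h|$, we have $\|L_{h,T}\|_2\le q^{-m/2}$ and $\|L_{h,T}\|_\infty\le2^m$. Hence
\[
\|L_{h,T}\|_K\le\big(2^{m(K-2)}q^{-m}\big)^{1/K}\le(2q^{-1/K})^m.
\]
By H\"older's inequality, the term of $T$ in~\eqref{eq:expand} has absolute value at most $(2q^{-1/K})^{|T|}$. Since $|\cE|\le K2^k|X|$, for all large $q$ we get
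\[
|\Dyes(\mathcal R)-\Dno(\mathcal R)|\le2^{|\cE|}(2q^{-1/K})^{|X|/(4K)}\le2^{-|\cE|}.
\]
A deterministic $s$-bit protocol accepts on a disjoint union of at most $2^s$ rectangles, and a randomized protocol is a mixture of deterministic ones. This proves the theorem. \qed

\appendix
\section{Theorems~\ref{thm:comm} and~\ref{thm:red} Imply Theorems~\ref{thm:vc} and~\ref{thm:dich}}

\paragraph{From algorithms to protocols:} fix $\cJ$ and $\eps$. Take $k,K,\xi$ from Theorem~\ref{thm:red}, then $\Delta$ from Lemma~\ref{lem:hdx}, and then $q$ from Theorem~\ref{thm:comm}.

Given a large $n$, choose a complex for which $n_0=C|X|$ is at most $\eps n$ and at least a constant multiple of $n$. Take $\lfloor n/n_0\rfloor$ disjoint copies of $\cI$, and add isolated variables to reach $n$. The padding changes the optimum by at most $\eps$.

Suppose that an algorithm distinguishes $\opt\le\lp(\cJ)+2\eps$ from $\opt\ge\opt(\cJ)-2\eps$ on instances of degree at most $Kd$. Then it distinguishes $\Dyes$ from $\Dno$ with advantage $1/3-o(1)$.

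The players can simulate a $p$-pass, $S$-space algorithm with $O(KpS)$ bits, by handing over its memory after each list. They can simulate a query with $Kd$ bits, since each player only has to say which of the $d$ public constraints at that variable they hold. By Theorem~\ref{thm:comm}, both $pS$ and the number of queries are $\Omega(|\cE|)=\Omega(n)$.

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Use the template with $D=\{0,1,\top\}$, costs $c(0)=c(1)=0$ and $c(\top)=1$, and the relation $D^2\setminus\{(0,0),(1,1)\}$. The optimum of a graph is the smallest fraction of vertices whose deletion makes it bipartite. The complete graph on $m$ vertices has $\lp=0$ and $\opt=1-2/m$. Taking $m$ large and rescaling $\eps$ gives the theorem for graphs in which several players may hold the same edge.

To remove repeated edges, choose a large constant $m'$. Color the pairs of distinct elements of $[m']$ by $[K]$ so that any two subsets of size at least $\eps m'$ are joined by a pair of every color. A random coloring has this property. Replace each vertex by $m'$ copies. Player $h$ replaces each of their edges $uv$ by the edges between $(u,a)$ and $(v,b)$, for all $a,b$ such that $\{a,b\}$ has color $h$.

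The new graph is simple, and the locality property and the first case are preserved. Given an independent set in the new graph, the vertices with at least $\eps m'$ copies in it are independent in the old graph. So the independence ratio grows by at most $\eps$, and we rescale $\eps$ again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
The function $g$ is nondecreasing, and disjoint unions show that it is concave. So it is continuous at every $\alpha>\min c$.

If $\beta<g(\alpha)$, there is therefore an instance $\cJ$ with $\lp(\cJ)<\alpha$ and $\opt(\cJ)>\beta$. The simulation above proves the second item.

If $\beta>g(\alpha)$, then $\beta>g(\alpha+\eps)$ for some $\eps>0$. It suffices to estimate $\lp(\cI)$ within $\eps/3$. Consider the modified program in which local distributions may violate their constraints, and each constraint adds $r/n$ times its violation probability to the objective. Here $r$ is the maximum arity.

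We claim that this program has the same optimum. Take any solution of it. For a variable $u$ and a value $a\ne\top$, let $m_u(a)$ be the largest probability, over constraints containing $u$, that the constraint is violated and $u=a$. Move mass $m_u(a)$ from $a$ to $\top$ in $\mu_u$. In each local distribution, first replace violating tuples by the all-$\top$ tuple. Then turn further entries into $\top$ at random, so as to match the new marginals. This gives a feasible solution of the original program. Its cost increases by at most $\frac1n\sum_{u,a}m_u(a)$, which is at most the penalty that was removed.

Up to an affine change of the objective, the modified program is the basic linear program of a bounded-degree Max-CSP. The rational costs are expressed by repeated unary predicates. The optimum of such a program can be estimated within any fixed multiple of $n$ using $O(1)$ queries~\cite{Yos11}. Each query can be answered in one pass with $O(\log n)$ space.
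\end{proof}

\section{Proof of Theorem~\ref{thm:sos}}
Use the Vertex Cover template, with $D=\{0,1\}$, $\top=1$, $c(a)=a$ and relation $D^2\setminus\{(0,0)\}$. Let $\cJ$ be a complete graph on $m\ge2/\eps$ vertices, so that $\lp(\cJ)=1/2$ and $\opt(\cJ)=1-1/m$. Apply Theorem~\ref{thm:red} with error $\eps/2$ to a sound input, which exists by Theorem~\ref{thm:comm}. The resulting graph has $n=C|X|$ vertices, bounded degree, and minimum cover at least $(1-\eps)n$. We build the pseudo-cover by the method of Grigoriev and Schoenebeck~\cite{Gri01,Sch08}.

\paragraph{A functional on assignments:} write equation $e$ as $\varphi_e(y)=b_e$, where $\varphi_e(y)=z_e(y)_2-a_ez_e(y)_1$. The \emph{width} of a linear form in $y$ is the number of faces on which it depends. Put $t=|X|/(8K)$ and $w=t/(2\Delta)$.

Let $\lambda\in\F_q^{\cE}$ have support $T$ with $|T|\le2t$. The form $\sum_e\lambda_e\varphi_e$ depends on every light endpoint $\tau$ of an equation in $T$. This is because evaluations of the second polynomial in $y_\tau$ at up to $d(\tau)$ distinct points are linearly independent. By Lemma~\ref{lem:light},
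\begin{equation}\label{eq:width}
\mathrm{width}\Big(\sum_e\lambda_e\varphi_e\Big)\ge\frac{|T|}{2\Delta}.
\end{equation}
Call a form $\varphi$ of width at most $w$ \emph{derivable} if $\varphi=\sum_e\lambda_e\varphi_e$ for some $\lambda$ with support of size at most $t$. By~\eqref{eq:width}, this $\lambda$ is unique. Also by~\eqref{eq:width}, a linear combination of two derivable forms is derivable whenever its width is at most $w$.

On the characters of width at most $w$, define
\[
\mathcal L\big[\mathbf e(\varphi(y))\big]=\begin{cases}\mathbf e\big(\sum_e\lambda_eb_e\big)&\text{if $\varphi$ is derivable,}\\0&\text{otherwise,}\end{cases}
\]
and extend linearly. Then $\mathcal L[1]=1$, and $\mathcal L$ is real on real functions.

Among forms of width at most $w/2$, having a derivable difference is an equivalence relation. The moment matrix of $\mathcal L$ is block diagonal over its classes. Each block has the form $\mathbf v\mathbf v^*$, where $\mathbf v$ records the values of $\mathcal L$ on the differences from a fixed representative. So $\mathcal L[|f|^2]\ge0$ on the span of these characters.

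If $\varphi$ has width at most $w-2$ and $s\in\F_q$, then $\varphi$ is derivable exactly when $\varphi+s\varphi_e$ is. Averaging over $s$ gives
\begin{equation}\label{eq:sat}
\mathcal L\big[f\cdot\mathbf 1[\varphi_e(y)=b_e]\big]=\mathcal L[f]
\end{equation}
for every $f$ in the span of the characters of width at most $w-2$.

\paragraph{Transferring it to the graph:} substitute $x_v=f^y(v)$, where $f^y$ is the assignment from the completeness proof of Theorem~\ref{thm:red}. Each $x_v$ is a Boolean function of $O(1)$ faces. Composing $\mathcal L$ with this substitution therefore gives a normalized functional $\widetilde{\mathbf E}$ of degree $\delta n$, for a constant $\delta>0$, that is nonnegative on squares.

By fact (b) of that proof, for each edge $uv$ the product $(1-x_u)(1-x_v)$ vanishes whenever $y$ satisfies a certain set of $O(1)$ equations. Applying~\eqref{eq:sat} to each of them gives $\widetilde{\mathbf E}[(1-x_u)(1-x_v)f]=0$.

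By fact (a), the average of $x_v$ over the vertices above a fixed $\sigma$ is at most $1/2+\eps$ for every $y$. The difference between $1/2+\eps$ and this average is a nonnegative function of $O(1)$ faces, so it is the square of such a function. Summing over $\sigma$ gives $\widetilde{\mathbf E}[\sum_vx_v]\le(1/2+\eps)n$. \qed

\end{document}
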